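\documentclass{amsart}

\usepackage{amsmath}
\usepackage{amsthm}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}

\theoremstyle{definition}
\newtheorem{dfn}[theorem]{Definition}

\newcommand{\Z}{\mathcal{Z}}

\title{Tensor Products with a Simple $C^*$-Algebra of Stable Rank One}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the tensor product of two simple, separable, unital, nuclear, infinite dimensional $C^*$-algebras absorbs the Jiang--Su algebra as soon as one factor has stable rank one. If the other factor is not nuclear, the product is still tracially $\Z$-absorbing, so it is purely infinite or has stable rank one. In particular, the crossed product of a free minimal $\mathbb{Z}^d$-action, whatever its mean dimension, has these properties after tensoring with any such algebra.
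\end{abstract}
\maketitle

Let $A$ and $D$ be simple, separable, unital, nuclear, infinite dimensional $C^*$-algebras. If one of them is not stably finite, then $A\otimes D$ is purely infinite by a theorem of Kirchberg \cite[Theorem 4.1.10]{R02}. For stably finite factors, it is a well-known question whether $A\otimes D$ must absorb the Jiang--Su algebra $\Z$ (see \cite{STW}). By \cite{R04}, this would also give it stable rank one. Elliott and Niu \cite{EN} proved $\Z$-stability for the tensor square of the crossed product of a minimal homeomorphism, and Dadarlat and Toms \cite{DT} proved it for infinite tensor powers of approximately subhomogeneous algebras. We answer the question whenever one factor has stable rank one. No inductive limit structure and no bound on the radius of comparison is required of either factor, and the second factor may have any stable rank and any trace simplex. Stable rank one holds for simple diagonal AH algebras \cite{EHT}, for crossed products of minimal homeomorphisms \cite{Lut,AL}, and for those of free minimal $\mathbb{Z}^d$-actions \cite{LN}. These classes contain many algebras that are not themselves $\Z$-stable \cite{Vil,GK}.

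Our starting point is the method of Lutley \cite{Lut}, which descends from that of Elliott, Ho and Toms \cite{EHT}. There an element is viewed as a large matrix, conjugated by unitaries into a narrow band, and then shifted into triangular form. Simplicity provides the small amount of room that the shift consumes. We use this mechanism with stable rank one as the hypothesis instead of the conclusion. Stable rank one supplies the unitaries, and simplicity makes the single block lost in the shift as small as we please in the Cuntz semigroup.

In section 1 we carry this out for self-adjoint elements. In section 2 we deduce that an algebra of stable rank one has real rank zero modulo Cuntz-null families, a notion we take from \cite{FLL}. This sharpens the corresponding tracial theorem of Fu \cite{Fu}, and it makes Zhang's Riesz decomposition \cite{Zh} available, much as Vaccaro \cite{Vac} uses it in the tracial setting. In section 3 we show that the unit of an arbitrary simple algebra can be divided on average, by a separation argument in the spirit of \cite{HKW}. Section 4 combines these facts to show that tensoring removes perforation up to a factor of six. In section 5 we prove the main theorem. That section also uses the fact that simple nuclear algebras of stable rank one have uniform property $\Gamma$, which follows from the recent preprints \cite{Fu,OAI}. For AH algebras and for the crossed products above, this fact is proved independently of \cite{OAI} in \cite{Vac}.

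\section{Tridiagonal Forms}

The symbol $\otimes$ denotes the minimal tensor product. We write $\precsim$ for Cuntz subequivalence, $W(A)$ for the ordered semigroup of classes $[a]$ of positive matrices over $A$, and $V(A)$ for the Murray--von Neumann monoid. For projections, $\precsim$ is Murray--von Neumann subequivalence. We use the following standard facts about positive elements \cite{R92,GP}.
\begin{enumerate}
\item[(W1)] $a\precsim b$ if and only if $(a-\epsilon)_+\precsim b$ for all $\epsilon>0$. In that case, for each $\epsilon>0$ there is $\delta>0$ with $(a-\epsilon)_+\precsim(b-\delta)_+$.
\item[(W2)] If $a-\epsilon\leq b$ then $(a-\epsilon)_+\precsim b$. Also $a+b\precsim a\oplus b$, and $[x^*x]=[xx^*]$ for every $x$.
\item[(W3)] Let $A$ be simple, unital and infinite dimensional, and let $h\in A_+$ be non-zero. Then $[1]\leq m[h]$ for some $m$. For each $n$ there is a non-zero $g\in A_+$ with $n[g]\leq[h]$. Any two non-zero positive elements dominate a common non-zero one in the order $\precsim$.
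\end{enumerate}
We also use that stable rank one passes to matrix algebras and hereditary subalgebras \cite[Proposition 2.10]{GP}.

The first lemma is a version of Householder's reduction. In the terminology of \cite{Lut}, it produces a matrix of diagonal radius two.

\begin{lemma}\label{band}
Suppose that $A$ is unital and has stable rank one. Let $h\in A_+$, put $C=\overline{hAh}$, and let $w\in M_N(C)$ be self-adjoint. For every $\epsilon>0$ there are a self-adjoint $w'\in M_N(C)$ with $\|w-w'\|<\epsilon$ and a unitary $U\in M_N(A)$ of the form $1\oplus U'$ such that $T=U^*w'U$ lies in $M_N(C)$ and
\begin{enumerate}
\item $T_{i,j}=0$ whenever $|i-j|\geq2$;
\item for each $j<N$ there is $\delta_j>0$ with $T_{j,j+1}=T_{j+1,j}\geq\delta_jh$.
\end{enumerate}
\end{lemma}
\begin{proof}
We use induction on $N$, the case $N=1$ being trivial. Write
$$w=\begin{bmatrix}w_{1,1}&t^*\\ t&w_0\end{bmatrix},$$
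where $t$ is a column of length $N-1$. Let $z\in M_{N-1}(C)$ have first column $t$ and all other columns zero, so that $|z|=\mathrm{diag}(|t|,0,\ldots,0)$. Approximate $z$ by an invertible element $g\in M_{N-1}(C)+\mathbb{C}1$, and write $g=v|g|$ with $v$ a unitary of the same algebra. As $g$ approaches $z$, $|g|$ approaches $|z|$. We may therefore choose $g$ and $\delta_1>0$ such that, with $s=|t|+\delta_1h$, the column
$$t'=v\,(s,0,\ldots,0)^{\mathrm{tr}}$$
is within $\epsilon/2$ of $t$. The entries of $t'$ lie in $C$.

Replace $t$ by $t'$ and $t^*$ by $t'^*$ in $w$, and conjugate by $1\oplus v$. The first column becomes $(w_{1,1},s,0,\ldots,0)^{\mathrm{tr}}$, and the lower right corner becomes $v^*w_0v\in M_{N-1}(C)$. Apply the inductive hypothesis to this corner with tolerance $\epsilon/2$. The resulting unitary $U_1$ fixes the first coordinate of the corner, so conjugating by $1\oplus U_1$ does not change the first row or column. Take $U=1\oplus vU_1$.
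\end{proof}

Shifting the columns of such a matrix by one place makes it triangular, at the cost of one block. This confines its kernel to that block.

\begin{lemma}\label{kernel}
Suppose that $A$ is simple and unital, and has stable rank one or real rank zero. Let $a\in A$ be self-adjoint, let $h\in A_+$ be non-zero, and let $\epsilon>0$. Then there are a self-adjoint $a'\in A$ and $\delta>0$ such that $\|a-a'\|<\epsilon$ and $(\delta-|a'|)_+\precsim h$.
\end{lemma}
\begin{proof}
If $A$ has real rank zero we may take $a'$ invertible, so assume that $A$ has stable rank one. By simplicity, $1=\sum_{i=1}^Nr_i^*h^2r_i$ for some $r_i\in A$. Let $V$ be the column with entries $hr_i$. Then $V^*V=1$, and $P=VV^*$ is a projection. The element $w=V(a-1)V^*$ lies in $M_N(\overline{hAh})$, and
$$1+w=VaV^*+(1-P).$$
Apply Lemma~\ref{band} to obtain $w'$, $U$ and $T$, and put $X=1+w'$.

If $w'$ is close enough to $w$, then $(1-P)X(1-P)$ has an inverse $S$ in the corner defined by $1-P$. Set
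$$Y=V-SXV,\qquad a'=V^*XY=V^*XV-V^*XSXV.$$
Then $a'$ is self-adjoint. As $w'\to w$ we have $S\to 1-P$, $(1-P)XV\to0$ and $V^*XV\to a$, so we may assume that $\|a-a'\|<\epsilon$. Since $(1-P)XY=0$ and $V^*S=0$, we also have
\begin{equation}\label{schur}
XY=Va',\qquad V^*Y=1.
\end{equation}

Let $y_1$ be the first entry of $U^*Y$, and put $t=hy_1$. We claim that $a'^2+t^*t$ is invertible. If it is not, then in some unital representation of $A$ on a Hilbert space $H$ there is a vector $\xi\neq0$ with $a'\xi=t\xi=0$. Put $\eta=U^*Y\xi\in H^N$. By \eqref{schur},
$$(1+T)\eta=0,\qquad h\eta_1=0.$$
As $\eta=-T\eta$, every $\eta_j$ lies in $\overline{hH}$, on which $h$ is injective. Thus $\eta_1=0$. If $\eta_1=\cdots=\eta_j=0$ with $j<N$, then row $j$ of the equation reads $T_{j,j+1}\eta_{j+1}=0$. Since $T_{j,j+1}\geq\delta_jh$, this gives $h\eta_{j+1}=0$, and so $\eta_{j+1}=0$. Hence $\eta=0$, and $\xi=V^*U\eta=0$. This contradiction proves the claim.

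Choose $\delta>0$ with $a'^2+t^*t\geq2\delta^2$, and put $f=(\delta-|a'|)_+$. Then
$$ft^*tf\geq f(2\delta^2-a'^2)f\geq\delta^2f^2,$$
and therefore $f\precsim t^*t\precsim h$.
\end{proof}

\section{A Quotient of Real Rank Zero}

Throughout this section, $A$ is simple, unital and infinite dimensional, and has stable rank one or real rank zero. Let $I$ be the set of non-zero positive elements of $A$. We say that a statement holds for all small $f\in I$ if there is $f_0\in I$ such that it holds whenever $f\precsim f_0$. By (W3), finitely many such statements hold simultaneously for all small $f$.

\begin{dfn}
Let $L=\ell^\infty(I,A)$. Let $N_0$ be the set of $x=(x_f)\in L$ such that, for every $g\in I$, we have $x_f^*x_f\precsim g$ for all small $f$. We write $Q(A)$ for $L/\overline{N_0}$, and we map $A$ into it by constant families.
\end{dfn}

The set $N_0$ is a self-adjoint two-sided ideal. It is closed under adjoints and under multiplication by elements of $L$ by (W2). It is closed under addition because $(x+y)^*(x+y)\leq2(x^*x+y^*y)$ and each $g\in I$ satisfies $2[g']\leq[g]$ for some $g'\in I$. We allow $Q(A)=0$, which occurs when $A$ is purely infinite.

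\begin{lemma}\label{rrzero}
$Q(A)$ has real rank zero.
\end{lemma}
\begin{proof}
Let $(a_f)\in L$ be self-adjoint and let $\epsilon>0$. By Lemma~\ref{kernel}, choose self-adjoint $a_f'$ and $\delta_f>0$ with $\|a_f-a_f'\|<\epsilon$ and $(\delta_f-|a_f'|)_+\precsim f$. Put
$$\chi_f(t)=\max(-1,\min(1,t/\delta_f)),\qquad b_f=a_f'+\epsilon\chi_f(a_f').$$
Then $\|b_f-a_f\|\leq2\epsilon$. Since $|t+\epsilon\chi_f(t)|\geq\epsilon$ whenever $|t|\geq\delta_f$, we have
$$(\epsilon-|b_f|)_+\precsim(\delta_f-|a_f'|)_+\precsim f.$$
Thus the family $((\epsilon-|b_f|)_+)$ lies in $N_0$. The image $b$ of $(b_f)$ in $Q(A)$ therefore satisfies $|b|\geq\epsilon$, and so it is invertible.
\end{proof}

We record two consequences. First, hereditary subalgebras of $Q(A)$ have approximate units of projections \cite{BP}. Hence for $a\in A_+$ and $\epsilon>0$ there is a projection $p\in Q(A)$ with
\begin{equation}\label{sandwich}
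(a-\epsilon)_+\precsim p\precsim a\quad\text{in }Q(A).
\end{equation}

Second, $V(Q(A))$ is a refinement monoid \cite{Zh,AP}. This means that whenever $\sum_ix_i=\sum_jy_j$, there are $w_{i,j}$ with $\sum_jw_{i,j}=x_i$ and $\sum_iw_{i,j}=y_j$. Induction on $k$ then shows that any $k$ decompositions of one element have a common refinement. Explicitly, if $x=\sum_{j=1}^nw_{s,j}$ for $s=1,\ldots,k$, then there are elements $x_J$, indexed by the maps $J:\{1,\ldots,k\}\to\{1,\ldots,n\}$, such that
\begin{equation}\label{common}
x=\sum_Jx_J,\qquad w_{s,j}=\sum_{J:\,J(s)=j}x_J.
\end{equation}

The next lemma is the usual division argument in a refinement monoid. Inequalities involving $[g]$ are read in $W(Q(A))$.

\begin{lemma}\label{divide}
Let $x\in V(Q(A))$, $g\in I$ and $n\geq1$. There is $y\in V(Q(A))$ with
$$x\leq ny\leq x+n[g].$$
\end{lemma}
\begin{proof}
By \eqref{sandwich} there is $q\in V(Q(A))$ with $[(g-\epsilon)_+]\leq q\leq[g]$, where $(g-\epsilon)_+\neq0$. By (W3), $x\leq lq$ for some $l$. Refinement gives $x=x_1+\cdots+x_l$ with $x_i\leq q$.

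Write $q=x_i+x_i'$ for each $i$, and take a common refinement of these $l$ decompositions. We obtain $q=\sum_Sq_S$, indexed by the subsets $S\subseteq\{1,\ldots,l\}$, with $x_i=\sum_{S\ni i}q_S$. Thus $x=\sum_S|S|\,q_S$. The element $y=\sum_S\lceil|S|/n\rceil\,q_S$ satisfies $x\leq ny\leq x+nq$.
\end{proof}

Comparisons made over $Q(A)$ descend to $A$, up to an arbitrarily small summand.

\begin{lemma}\label{lift}
Let $D$ be a unital $C^*$-algebra, and let $a,b$ be finite direct sums of elements of the form $x\otimes d$ with $x\in A_+$ and $d\in D_+$. Suppose that $a\precsim b$ over $Q(A)\otimes_{\max}D$. Then for every $\epsilon>0$ and $g\in I$,
$$(a-\epsilon)_+\precsim b\oplus(g\otimes1)\quad\text{over }A\otimes D.$$
\end{lemma}
\begin{proof}
Write $\odot$ for the algebraic tensor product. After adding zero summands, we may regard $a$ and $b$ as elements of $A\odot M_m(D)$. The kernel of the surjection
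$$L\otimes_{\max}M_m(D)\to Q(A)\otimes_{\max}M_m(D)$$
is the closure of $N_0\odot M_m(D)$. Hence there are $r\in L\odot M_m(D)$ and $z\in N_0\odot M_m(D)$ with $\|r^*br+z-a\|<\epsilon$. Replacing $z$ by its real part, we may assume that it is self-adjoint. Evaluating at $f\in I$ gives
$$a-\epsilon\leq r_f^*br_f+|z_f|\quad\text{in }A\otimes M_m(D).$$
By (W2), $(a-\epsilon)_+\precsim b\oplus|z_f|$.

Write $z=\sum_{i=1}^Mx^i\otimes d_i$ with $x^i\in N_0$, and choose $g'\in I$ with $Mm[g']\leq[g]$. For small $f$ we have $(x^i_f)^*x^i_f\precsim g'$ for every $i$. Then $[|z_f|]\leq Mm[g'\otimes1]\leq[g\otimes1]$.
\end{proof}

\section{Averaging over Quasitraces}

For a unital $C^*$-algebra $D$, let $QT(D)$ be the compact convex set of normalized $2$-quasitraces, and put $d_\tau(a)=\lim_m\tau(a^{1/m})$. When $D$ is exact, these quasitraces are the tracial states \cite{Haa}. The following lemma is standard, and its hypothesis is vacuous if $QT(D)$ is empty.

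\begin{lemma}\label{multiples}
Let $D$ be simple and unital, and let $x,y$ be positive matrices over $D$ with $y\neq0$. Suppose that $d_\tau(x)<d_\tau(y)$ for all $\tau\in QT(D)$. Then for each $\epsilon>0$ there is $l\geq1$ with $l[(x-\epsilon)_+]\leq l[y]$.
\end{lemma}
\begin{proof}
Let $d$ be a state on $W(D)$ with $d([1])=1$. Its regularization $\bar d([a])=\sup_{\eta>0}d([(a-\eta)_+])$ is a lower semicontinuous dimension function \cite{R92}, so it equals $d_\tau$ for some $\tau\in QT(D)$ \cite{BH}. Hence
$$d([(x-\epsilon)_+])\leq d_\tau(x)<d_\tau(y)\leq d([y]).$$
Since $[y]$ is an order unit, \cite[Proposition 2.1]{OPR} gives $l$ with $(l+1)[(x-\epsilon)_+]\leq l[y]$.
\end{proof}

We do not assume that the unit of $D$ can be divided into $k$ nearly equal parts. What always exists is a list of elements, each of which is at least a $k$th of the unit, and whose average is at most twice that.

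\begin{lemma}\label{average}
Let $D$ be simple, unital and infinite dimensional, and let $k\geq1$. There are $n\geq1$ and $c_1,\ldots,c_n\in W(D)$ such that
$$[1]\leq kc_j\quad\text{for every }j,\qquad k\sum_{j=1}^nc_j\leq2n[1].$$
\end{lemma}
\begin{proof}
Put $\eta=1/(2k)$. Order zero maps will always be completely positive and contractive. They correspond to homomorphisms from the cone $C_0((0,1])\otimes M_k$ \cite{WZ}, and this cone is projective \cite{Lor}.

We first show that for each $\tau\in QT(D)$ there is an order zero map $\phi:M_k\to D$ with $\tau(1-\phi(1))<\eta$. Fix a free ultrafilter $\omega$. The quotient
$$R=\ell^\infty(D)\big/\{(x_m):\textstyle\lim_\omega\tau(x_m^*x_m)=0\}$$
is a finite $AW^*$-algebra (\cite[Section I.4]{BH}, \cite[Section 4]{Haa}) containing $D$ unitally. Since $D$ has no finite dimensional representations, $R$ has no summand of type I. It is therefore of type $\mathrm{II}_1$, and it contains a unital copy of $M_k$ \cite[Section 19]{Ber}. Lift this copy to a sequence of order zero maps $\phi_m:M_k\to D$. Then $\lim_\omega\tau(1-\phi_m(1))=0$, and some $\phi_m$ is as required.

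Suppose that $QT(D)$ is non-empty. By compactness there are order zero maps $\phi_1,\ldots,\phi_r$ such that the continuous affine functions $F_i(\tau)=\tau(1-\phi_i(1))$ satisfy $\min_iF_i<\eta$ everywhere. The compact convex set
$$\{(F_1(\tau),\ldots,F_r(\tau)):\tau\in QT(D)\}$$
is then disjoint from $[\eta,\infty)^r$. Separating the two sets gives a convex combination of the $F_i$ which is everywhere less than $\eta$. We may take its coefficients to be rational. Allowing repetitions, we obtain order zero maps $\phi_1,\ldots,\phi_m$ with
\begin{equation}\label{mean}
\sum_{j=1}^m\tau(1-\phi_j(1))<m\eta\quad\text{for all }\tau\in QT(D).
\end{equation}
If $QT(D)$ is empty, take $m=1$ and $\phi_1=0$, so that \eqref{mean} holds vacuously.

Put $b_j=\phi_j(e_{1,1})\oplus(\frac12-\phi_j(1))_+$. The element $\phi_j(1)+(\frac12-\phi_j(1))_+$ is invertible, and $[\phi_j(1)]=k[\phi_j(e_{1,1})]$. Hence $[1]\leq k[b_j]$. By (W1), there is $\epsilon>0$ with $[1]\leq k[(b_j-\epsilon)_+]$ for all $j$. Moreover,
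$$d_\tau(b_j)\leq\frac1k+2\tau(1-\phi_j(1)),$$
so \eqref{mean} gives $k\sum_jd_\tau(b_j)<2m$ for all $\tau$. By Lemma~\ref{multiples}, there is $l$ with
$$lk\sum_{j=1}^m[(b_j-\epsilon)_+]\leq2lm[1].$$
Take $n=lm$, and let the list $c_1,\ldots,c_n$ consist of $l$ copies of each $[(b_j-\epsilon)_+]$.
\end{proof}

\section{Comparison in Tensor Products}

For $C^*$-algebras $B$ and $D$, the formula $[b]\otimes[d]=[b\otimes d]$ defines a map from $W(B)\times W(D)$ to $W(B\otimes_{\max}D)$, and likewise to $W(B\otimes D)$. This map is additive and order preserving in each variable. In particular, an integer multiple can be moved from one side of the tensor sign to the other.

\begin{theorem}\label{six}
Let $A$ and $D$ be simple, unital and infinite dimensional, and suppose that at least one of them has stable rank one or real rank zero. Let $e,h\in A_+$ satisfy $k[e]\leq k[h]$ for some $k\geq1$. Then
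$$[e\otimes1]\leq6[h\otimes1]\quad\text{in }W(A\otimes D).$$
\end{theorem}
\begin{proof}
We may assume that $h\neq0$. Fix $\epsilon>0$.

Suppose first that the hypothesis holds for $D$. By Lemma~\ref{divide} and (W3), there is $y\in V(Q(D))$ with $[1]\leq ky\leq2[1]$. Over $A\otimes_{\max}Q(D)$ we then have
$$[e\otimes1]\leq k[e]\otimes y\leq k[h]\otimes y\leq2[h\otimes1].$$
Choose $m$ with $[1]\leq m[h]$, and choose a non-zero $g\in D_+$ with $m[g]\leq[1]$. Then $[1\otimes g]\leq[h\otimes1]$. Lemma~\ref{lift}, with the factors interchanged, gives $[(e-\epsilon)_+\otimes1]\leq3[h\otimes1]$. This proves the theorem in this case.

Now suppose that the hypothesis holds for $A$. By (W1) there is $\delta>0$ with $k[(e-\epsilon)_+]\leq k[(h-\delta)_+]$. By \eqref{sandwich}, choose $x,p\in V(Q(A))$ with
$$[(e-2\epsilon)_+]\leq x\leq[(e-\epsilon)_+],\qquad[(h-\delta)_+]\leq p\leq[h].$$
Then $kx\leq kp$ in $V(Q(A))$. Let $c_1,\ldots,c_n\in W(D)$ be given by Lemma~\ref{average} for this value of $k$. Choose a non-zero $g\in A_+$ with
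\begin{equation}\label{tiny}
2k^2n^{k+1}[g]\leq[h].
\end{equation}

We divide $p$ into $n$ parts, one for each $c_j$. By Lemma~\ref{divide} and \eqref{tiny}, there is $y\in V(Q(A))$ with
$$p\leq ny\leq2[h].$$
Thus the sum of $k$ copies of $x$ is dominated by the sum of $n$ copies of $ky$. Refinement gives elements $w_{s,j}$, for $1\leq s\leq k$ and $1\leq j\leq n$, such that
\begin{equation}\label{matrix}
\sum_{j=1}^nw_{s,j}=x\quad\text{for each }s,\qquad\sum_{s=1}^kw_{s,j}\leq ky\quad\text{for each }j.
\end{equation}
Let $x=\sum_Jx_J$ be a common refinement, as in \eqref{common}.

Fix $J$ and put $c_J=\sum_{s=1}^kc_{J(s)}$. Adding the inequalities $[1]\leq kc_{J(s)}$ over $s$ gives $k[1]\leq kc_J$. Also $c_J\leq2kn[1]$, since each $c_j\leq2n[1]$. By Lemma~\ref{divide}, choose $y_J$ with $x_J\leq ky_J\leq x_J+k[g]$. In $W(Q(A)\otimes_{\max}D)$ we obtain
\begin{align*}
x_J\otimes[1]&\leq y_J\otimes k[1]\leq y_J\otimes kc_J=ky_J\otimes c_J\\
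&\leq x_J\otimes c_J+2k^2n[g\otimes1].
\end{align*}
Summing over the $n^k$ maps $J$ and using \eqref{tiny}, we find that
$$x\otimes[1]\leq\sum_Jx_J\otimes c_J+[h\otimes1].$$
We regroup the first term using \eqref{common}, and estimate it using \eqref{matrix} and Lemma~\ref{average}:
\begin{align*}
\sum_Jx_J\otimes c_J&=\sum_{j=1}^n\Big(\sum_{s=1}^kw_{s,j}\Big)\otimes c_j\leq y\otimes k\sum_{j=1}^nc_j\\
&\leq y\otimes2n[1]=2ny\otimes[1]\leq4[h\otimes1].
\end{align*}
Therefore $[(e-2\epsilon)_+\otimes1]\leq5[h\otimes1]$ over $Q(A)\otimes_{\max}D$. By Lemma~\ref{lift},
$$[(e-3\epsilon)_+\otimes1]\leq6[h\otimes1]\quad\text{over }A\otimes D.$$
Since $\epsilon$ was arbitrary, the theorem follows from (W1).
\end{proof}

It follows that elements of $A$ with small trace become small in the Cuntz semigroup of the tensor product, even if they are not small in that of $A$.

\begin{cor}\label{small}
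Let $A$ and $D$ be as in Theorem~\ref{six}, and let $b\in(A\otimes D)_+$ be non-zero. There is $\eta>0$ such that $e\otimes1\precsim b$ for every $e\in A_+$ satisfying $d_\tau(e)<\eta$ for all $\tau\in QT(A)$.
\end{cor}
\begin{proof}
Kirchberg's slice lemma \cite[Lemma 4.1.9]{R02} gives non-zero $a\in A_+$ and $d\in D_+$ with $a\otimes d\precsim b$. Choose $m$ with $[1]\leq m[d]$, and a non-zero $h\in A_+$ with $6m[h]\leq[a]$. Then $6[h\otimes1]\leq[b]$.

Choose $m'$ with $[1]\leq m'[h]$, and put $\eta=1/m'$. If $e$ is as in the statement, then $d_\tau(e)<d_\tau(h)$ for all $\tau$. For each $\epsilon>0$, Lemma~\ref{multiples} gives $k$ with $k[(e-\epsilon)_+]\leq k[h]$. Theorem~\ref{six} then gives $(e-\epsilon)_+\otimes1\precsim b$, and we conclude by (W1).
\end{proof}

\section{The Main Theorem}

Following Hirshberg and Orovitz \cite{HO}, a simple unital infinite dimensional $C^*$-algebra $B$ is \emph{tracially $\Z$-absorbing} if it has the following property. For every finite $F\subset B$, $\epsilon>0$, $n\geq1$ and non-zero $b\in B_+$, there is an order zero map $\psi:M_n\to B$ such that $1-\psi(1)\precsim b$ and
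$$\|[\psi(x),y]\|<\epsilon\quad\text{for all contractions }x\in M_n\text{ and all }y\in F.$$
For separable $B$, this property has three known consequences.
\begin{enumerate}
\item[(Z1)] $W(B)$ is almost unperforated \cite[Theorem 3.3]{HO}.
\item[(Z2)] $B$ is purely infinite or has stable rank one \cite{FLL}.
\item[(Z3)] If $B$ is nuclear, then $B\cong B\otimes\Z$ \cite[Theorem 4.1]{HO}.
\end{enumerate}

Let $A$ be simple, separable, unital, nuclear, infinite dimensional and stably finite. Then $QT(A)$ is the non-empty set $T(A)$ of tracial states \cite{BH,Haa}. We write $A_\omega$ for the norm ultrapower, and
$$A^\omega=\ell^\infty(A)\big/\{(a_m):\textstyle\lim_\omega\sup_{\tau\in T(A)}\tau(a_m^*a_m)=0\}$$
for the uniform tracial ultrapower. We need three results about such an algebra.
\begin{enumerate}
\item[(G1)] $A$ has uniform property $\Gamma$ if and only if, for every $n$, there is a unital homomorphism $M_n\to A^\omega\cap A'$ \cite[Theorem 4.6]{CETW}.
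\item[(G2)] If $A$ has stable rank one, then $A^\omega$ has real rank zero \cite{Fu}.
\item[(G3)] If $A^\omega$ has real rank zero, then $A$ has uniform property $\Gamma$ \cite{OAI}.
\end{enumerate}
In \cite{OAI}, (G3) is stated for the tracial ultrapower of the uniform tracial completion of $A$, which is the same algebra as $A^\omega$.

\begin{theorem}\label{tracial}
Let $A$ be simple, separable, unital, nuclear, infinite dimensional and stably finite, with uniform property $\Gamma$. Let $D$ be simple, unital and infinite dimensional. If at least one of $A$ and $D$ has stable rank one or real rank zero, then $A\otimes D$ is tracially $\Z$-absorbing.
\end{theorem}
\begin{proof}
The algebra $A\otimes D$ is simple. Let $F$, $\epsilon$, $n$ and $b$ be given, and let $\eta$ be provided by Corollary~\ref{small} for $b$.

By (G1) there is a unital homomorphism $M_n\to A^\omega\cap A'$. The natural map $A_\omega\cap A'\to A^\omega\cap A'$ is surjective \cite[Section 4]{KR}. Applying projectivity of the cone twice, we obtain homomorphisms
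$$\rho_m:C_0((0,1])\otimes M_n\to A$$
which together define a homomorphism into $A_\omega\cap A'$, and for which $u_m=\rho_m(\mathrm{id}\otimes1)$ satisfies
$$\lim_\omega\sup_{\tau\in T(A)}\tau(1-u_m)=0.$$

Put $f(t)=\min(1,2t)$ and $\psi_m(x)=\rho_m(f\otimes x)$. Each $\psi_m$ is an order zero map, and $1-\psi_m(1)=(1-2u_m)_+$. Hence
$$d_\tau(1-\psi_m(1))\leq2\tau(1-u_m)\quad\text{for all }\tau\in T(A).$$
For $\omega$-most $m$, the right side is less than $\eta$ for all $\tau$. For these $m$, Corollary~\ref{small} gives
$$1-\psi_m(1)\otimes1=(1-\psi_m(1))\otimes1\precsim b.$$

Along $\omega$, the elements $\psi_m(x)$ asymptotically commute with $A$, uniformly over contractions $x\in M_n$. Thus the elements $\psi_m(x)\otimes1$ asymptotically commute with elementary tensors, and hence with every element of $A\otimes D$. For a suitable $m$, the map $x\mapsto\psi_m(x)\otimes1$ has all the required properties.
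\end{proof}

\begin{theorem}\label{main}
Let $A$ and $D$ be simple, separable, unital, infinite dimensional $C^*$-algebras. Suppose that $A$ is nuclear and has stable rank one.
\begin{enumerate}
\item $A\otimes D$ is tracially $\Z$-absorbing, and $W(A\otimes D)$ is almost unperforated.
\item $A\otimes D$ is purely infinite or has stable rank one. It has stable rank one whenever $D$ has a tracial state.
\item If $D$ is nuclear, then $A\otimes D$ is $\Z$-stable.
\end{enumerate}
The same conclusions hold if $A$ is nuclear, stably finite and of real rank zero.
\end{theorem}
\begin{proof}
In both cases $A$ is stably finite and $A^\omega$ has real rank zero. In the first case this is (G2). In the second, it holds because $A^\omega$ is a quotient of $\ell^\infty(A)$. By (G3), $A$ has uniform property $\Gamma$, so Theorem~\ref{tracial} shows that $A\otimes D$ is tracially $\Z$-absorbing. Now apply (Z1), (Z2) and (Z3). If $D$ has a tracial state then so does $A\otimes D$, which is therefore not purely infinite.
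\end{proof}

In particular, the class of simple, separable, unital, nuclear $C^*$-algebras of stable rank one is closed under tensor products. We make no claim about pairs in which neither factor has stable rank one or real rank zero. Our final statement extends the tensor square theorem of \cite{EN}, and its proof does not use (G3).

\begin{cor}
Let $A$ be either the crossed product of a free minimal action of $\mathbb{Z}^d$, $d\geq1$, on a compact metrizable space, or a simple, separable, unital, infinite dimensional diagonal AH algebra. Then $A\otimes D$ is $\Z$-stable for every simple, separable, unital, nuclear, infinite dimensional $C^*$-algebra $D$.
\end{cor}
\begin{proof}
The algebra $A$ is simple and nuclear. It has stable rank one by \cite{LN} in the first case (see \cite{Lut,AL} for $d=1$) and by \cite{EHT} in the second. In both cases it has uniform property $\Gamma$ by \cite{Vac}. The result follows from Theorem~\ref{tracial} and (Z3).
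\end{proof}

\begin{thebibliography}{99}

\bibitem{AL} M. Alboiu and J. Lutley, \emph{The stable rank of diagonal ASH algebras and crossed products by minimal homeomorphisms}, M\"unster J. Math. 15 (2022).

\bibitem{AP} P. Ara and E. Pardo, \emph{Refinement monoids with weak comparability and applications to regular rings and $C^*$-algebras}, Proc. Amer. Math. Soc. 124 (1996).

\bibitem{Ber} S. K. Berberian, \emph{Baer $*$-Rings}, Springer, 1972.

\bibitem{BH} B. Blackadar and D. Handelman, \emph{Dimension functions and traces on $C^*$-algebras}, J. Funct. Anal. 45 (1982).

\bibitem{BP} L. G. Brown and G. K. Pedersen, \emph{$C^*$-algebras of real rank zero}, J. Funct. Anal. 99 (1991).

\bibitem{CETW} J. Castillejos, S. Evington, A. Tikuisis and S. White, \emph{Uniform property $\Gamma$}, Int. Math. Res. Not. (2022).

\bibitem{DT} M. Dadarlat and A. S. Toms, \emph{$\Z$-stability and infinite tensor powers of $C^*$-algebras}, Adv. Math. 220 (2009).

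\bibitem{EHT} G. A. Elliott, T. M. Ho and A. S. Toms, \emph{A class of simple $C^*$-algebras with stable rank one}, J. Funct. Anal. 256 (2009).

\bibitem{EN} G. A. Elliott and Z. Niu, \emph{The $C^*$-algebra of a minimal homeomorphism of zero mean dimension}, Duke Math. J. 166 (2017).

\bibitem{Fu} X. Fu, \emph{From stable rank one to real rank zero: a note on tracial approximate oscillation zero}, arXiv:2512.23911.

\bibitem{FLL} X. Fu, K. Li and H. Lin, \emph{Tracial approximate divisibility and stable rank one}, J. London Math. Soc. 106 (2022).

\bibitem{GP} E. Gardella and F. Perera, \emph{The modern theory of Cuntz semigroups of $C^*$-algebras}, arXiv:2212.02290.

\bibitem{GK} J. Giol and D. Kerr, \emph{Subshifts and perforation}, J. Reine Angew. Math. 639 (2010).

\bibitem{Haa} U. Haagerup, \emph{Quasitraces on exact $C^*$-algebras are traces}, C. R. Math. Acad. Sci. Soc. R. Can. 36 (2014).

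\bibitem{HKW} I. Hirshberg, E. Kirchberg and S. White, \emph{Decomposable approximations of nuclear $C^*$-algebras}, Adv. Math. 230 (2012).

\bibitem{HO} I. Hirshberg and J. Orovitz, \emph{Tracially $\Z$-absorbing $C^*$-algebras}, J. Funct. Anal. 265 (2013).

\bibitem{KR} E. Kirchberg and M. R\o rdam, \emph{Central sequence algebras and tensorial absorption of the Jiang--Su algebra}, J. Reine Angew. Math. 695 (2014).

\bibitem{LN} C. G. Li and Z. Niu, \emph{Stable rank of $C(X)\rtimes\Gamma$}, arXiv:2008.03361.

\bibitem{Lor} T. A. Loring, \emph{Lifting Solutions to Perturbing Problems in $C^*$-Algebras}, Fields Institute Monographs 8, 1997.

\bibitem{Lut} J. Lutley, \emph{The stable rank of diagonally constructed ASH algebras}, arXiv preprint, 2017.

\bibitem{OAI} OpenAI, \emph{Tracial projection methods and uniform property Gamma}, preprint, 2026, github.com/openai/math.

\bibitem{OPR} E. Ortega, F. Perera and M. R\o rdam, \emph{The corona factorization property, stability, and the Cuntz semigroup of a $C^*$-algebra}, Int. Math. Res. Not. (2012).

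\bibitem{R92} M. R\o rdam, \emph{On the structure of simple $C^*$-algebras tensored with a UHF-algebra, II}, J. Funct. Anal. 107 (1992).

\bibitem{R02} M. R\o rdam, \emph{Classification of nuclear, simple $C^*$-algebras}, Encyclopaedia Math. Sci. 126, Springer, 2002.

\bibitem{R04} M. R\o rdam, \emph{The stable and the real rank of $\Z$-absorbing $C^*$-algebras}, Internat. J. Math. 15 (2004).

\bibitem{STW} C. Schafhauser, A. Tikuisis and S. White, \emph{Nuclear $C^*$-algebras: 99 problems}, arXiv preprint, 2025.

\bibitem{Vac} A. Vaccaro, \emph{Stable rank one, tracial local homogeneity and uniform property $\Gamma$}, arXiv:2604.24682.

\bibitem{Vil} J. Villadsen, \emph{Simple $C^*$-algebras with perforation}, J. Funct. Anal. 154 (1998).

\bibitem{WZ} W. Winter and J. Zacharias, \emph{Completely positive maps of order zero}, M\"unster J. Math. 2 (2009).

\bibitem{Zh} S. Zhang, \emph{A Riesz decomposition property and ideal structure of multiplier algebras}, J. Operator Theory 24 (1990).

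\end{thebibliography}

\end{document}
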